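\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Nm}{\operatorname{Nm}}

\title{Rigid symplectic quotients and Noether's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
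We construct rational symplectic quotients $\C^{2n}/G$, for every $n\ge2$, for which the Poisson and the noncommutative Noether problems have a negative answer.
\end{abstract}

\maketitle

\section{Introduction}

We study quotients of a complex symplectic vector space by finite groups, up to birational maps that preserve the symplectic form. Let $P_n=\C[x_1,\dots,x_n,y_1,\dots,y_n]$, with the standard Poisson bracket $\{x_i,y_j\}=\delta_{ij}$, and let $K_n$ be its field of fractions. Let $A_n$ be the Weyl algebra and $D_n$ its skew field of fractions. A finite subgroup $G$ of $\Sp_{2n}(\C)$ acts on all of them, and Noether's problem takes two forms:
\begin{itemize}
\item Is $K_n^G$ isomorphic to $K_n$ as a Poisson field?
\item Is $D_n^G$ isomorphic to $D_n$?
\end{itemize}
The first is the \emph{Poisson Noether problem} of Baudry and Dumas, see \cite[Problem 1]{Sch}. The second is the \emph{noncommutative Noether problem} of Alev and Dumas \cite{AD1,AD2}, for symplectic actions. All isomorphisms in this paper are $\C$-linear.

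\begin{maintheorem}
For every $n\ge2$ and every even $r\ge12n^2$, there is a metacyclic subgroup $G=G_{n,r}$ of $\Sp_{2n}(\C)$, of order $4n(r^n+1)$, with the following properties.
\begin{itemize}
\item The field $K_n^G$ is purely transcendental over $\C$.
\item The Poisson field $K_n^G$ is not isomorphic to $K_n$.
\item The skew field $D_n^G$ is not isomorphic to $D_n$.
\end{itemize}
Different values of $r$ give non-isomorphic Poisson fields and non-isomorphic skew fields.
\end{maintheorem}

For $n=1$ both answers are always positive, so $\C^4$ is the smallest space where such examples can exist. The earlier negative answers that we know of, due to Tikaradze \cite{Tik}, come from quotients that are not even stably rational. These results are recalled in Section \ref{setting}. Note also that $D_n^G$ has finite index in $D_n$. Thus the analogue of L\"uroth's theorem fails for $D_2$, in infinitely many ways.

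The Main Theorem comes from a rigidity statement for a class of monomial groups which we call \emph{admissible} (Definition \ref{adm}). It involves an explicit abelian group of Poisson automorphisms of $K_n^G$, the \emph{twists} (Definition \ref{twist}).

\begin{theorem}\label{rigid}
Let $G$ and $G'$ be admissible subgroups of $\Sp_{2n}(\C)$.
\begin{itemize}
\item There is no Poisson field $L$ such that $K_n^G\cong\Frac(L\otimes K_1)$.
\item Every Poisson isomorphism $K_n^G\to K_n^{G'}$ is a twist followed by an element of $\Sp_{2n}(\C)$ that conjugates $G$ to $G'$.
\item We have $D_n^G\not\cong D_n$. Moreover, $D_n^G\cong D_n^{G'}$ if and only if $G$ and $G'$ are conjugate in $\Sp_{2n}(\C)$.
\end{itemize}
\end{theorem}

The proof is a symplectic version of the Noether--Fano method \cite{IM}: every possible maximal singularity of a linear system is either excluded or untwisted. Versions of that method for volume forms are due to Blanc \cite{Bl} and to Corti and Kaloghiros \cite{CK}. In equivariant birational geometry, Cheltsov, Dubouloz and Kishimoto \cite{CDK} showed that a large finite subgroup of a torus can force Sarkisov links to be toric. Proposition \ref{infinity} plays the same role here, with a different proof. Valuations have been used to distinguish Poisson fields in \cite{HTWZ,GZ}.

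We do not determine all the groups for which the two problems have a positive answer, and the constant $12n^2$ is not meant to be optimal. For instance, our argument does not decide the case of the group $G_{2,2}$, of order $40$.

\section{Setting and known results}\label{setting}

\subsection{Monomial groups}
Let $\T\subset\Sp_{2n}(\C)$ be the torus acting by $x_i\mapsto t_ix_i$, $y_i\mapsto t_i^{-1}y_i$. Put
\[
h_i=x_iy_i,\qquad h_\lambda=\sum\lambda_ih_i\quad(\lambda\in\C^n),\qquad k=\C(h_1,\dots,h_n).
\]
A function $f$ of $\T$-weight $\chi\in\Z^n$ satisfies $\{f,h_\lambda\}=\langle\lambda,\chi\rangle f$. The symplectic form is
\begin{equation}\label{omega}
\omega=\sum dx_i\wedge dy_i=\sum\dlog x_i\wedge dh_i .
\end{equation}
The normalizer $N(\T)$ acts on $h_1,\dots,h_n$ by signed permutations, with kernel $\T$. A finite subgroup $G$ of $N(\T)$ therefore fits in an exact sequence
\[
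1\longrightarrow G_0\longrightarrow G\longrightarrow W\longrightarrow1,
\]
where $G_0=G\cap\T$ and $W$ is a group of signed permutation matrices. An element lying over $w\in W$ sends $h_\lambda$ to $h_{w\lambda}$, and functions of weight $\chi$ to functions of weight $w\chi$. Let $\Lambda\subset\Z^n$ be the lattice of weights that are trivial on $G_0$. Its dual is
\[
\Lambda^\vee=\{\lambda\in\Q^n:\exp(2\pi\sqrt{-1}\,\lambda)\in G_0\},
\]
and it contains the standard basis $e_1,\dots,e_n$.

\begin{definition}\label{adm}
A finite subgroup $G\subset N(\T)$ is \emph{admissible} if:
\begin{itemize}
\item[(A1)] $W$ contains $-1$, contains no reflection, and permutes the lines $\C e_i$ transitively;
\item[(A2)] each $e_i$ is primitive in $\Lambda^\vee$;
\item[(A3)] $\Lambda^\vee$ contains $n$ linearly independent vectors all of whose coordinates have absolute value less than $1/(12n^2)$.
\end{itemize}
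\end{definition}

Condition (A1) forces $n\ge2$. Until the end of Section \ref{poisson}, the group $G$ is admissible, and we write
\[
K=K_n^G,\qquad F=K_n^{G_0}=\Frac k[\Lambda],\qquad k[\Lambda]=\bigoplus_{\chi\in\Lambda}k\,x^\chi .
\]
The extension $F/K$ is Galois with group $W$. Since $W$ acts faithfully on $k$, we have $F=K\otimes_{k^W}k$.

\subsection{Divisors}
By a \emph{divisor} of a function field we mean a valuation $v=\ord_E$, where $E$ is a prime divisor on some smooth model. We extend valuations to finite extensions without rescaling them, and keep the same letter.

Let $\pi$ be a uniformizer of $v$, and let $u_2,\dots,u_{2n}$ be units whose residues form a transcendence basis of $\C(E)$. The forms $\dlog\pi,du_2,\dots,du_{2n}$ are a basis of the module of logarithmic $1$-forms over the valuation ring. For a rational $p$-form $\eta$, let $v(\eta)$ be the least valuation of its coefficients in the associated basis of $p$-forms. So $\eta$ is logarithmic exactly when $v(\eta)\ge0$. We have $v(\dlog a)\ge0$ for every $a\neq0$, with equality if $v(a)\ne0$. In characteristic zero, a basis of logarithmic forms remains one in a finite extension. Hence $v(\eta)$ does not change in such an extension.

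\begin{definition}
A divisor $v=\ord_E$ of $K$ or $F$ is
\begin{itemize}
\item \emph{symplectic} if $\omega$ is regular and non-degenerate at the generic point of $E$,
\item \emph{logarithmic} if $v(\omega)=v(\omega^n)=0$.
\end{itemize}
It is \emph{at infinity} if $v(h_i)<0$ for some $i$, and \emph{at finite distance} otherwise.
\end{definition}

The first two notions are preserved by Poisson isomorphisms. If $v$ is symplectic, then $v(\omega^n)=1$ and $\omega^{n-1}|_E\ne0$, so that $v(\omega^{n-1})=0$.

The function $\{a,b\}/ab$ is the value of the Poisson bivector on $\dlog a\wedge\dlog b$. Along a symplectic divisor the bivector is regular, and logarithmic $2$-forms have at most a simple pole. Along a logarithmic divisor the bivector takes regular values on logarithmic $2$-forms. For a divisor $v$ of $K$ and $a,b\in K_n$, this gives
\begin{equation}\label{bracket}
v(\{a,b\})\ge
\begin{cases}
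v(a)+v(b)-1&\text{if $v$ is symplectic,}\\
v(a)+v(b)&\text{if $v$ is logarithmic.}
\end{cases}
\end{equation}

\subsection{Known results}
For finite subgroups of $\mathrm{SL}_2(\C)$, the isomorphism $D_1^G\cong D_1$ is due to Alev and Dumas \cite{AD1}, and its Poisson analogue to Baudry, see \cite{Sch}.

Most further work concerns subgroups of $\mathrm{GL}_n(\C)$ acting on $T^*\C^n$. For these, both answers are positive as soon as $\C^n/G$ is rational, by Futorny and Schwarz \cite{FS} and Schwarz \cite{Sch}. In the other direction, for $G\subset\mathrm{GL}_n(\Z)$, Tikaradze \cite{Tik} showed that $D_n^G\cong D_n$ implies stable rationality of the quotient in large characteristic. He deduced negative answers from Saltman's counterexamples to the classical Noether problem. By the first item of the Main Theorem, no invariant of the underlying field can detect our examples.

\section{Divisors at infinity}

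In this section, $v$ is a symplectic or logarithmic divisor of $K$ at infinity, and $s=-\min_iv(h_i)>0$. We show that no non-zero invariant polynomial vanishes along $v$.

\begin{lemma}\label{translation}
We have $v(P)\le0$ for every non-zero $P\in\C[h_1,\dots,h_n]$.
\end{lemma}

\begin{proof}
Let $\mathcal O\subset F$ be the valuation ring. The $F$-vector space spanned by the $dh_i$ contains two $\mathcal O$-lattices: the lattice $\mathcal H=\bigoplus\mathcal O\,dh_i$, and the lattice $\mathcal L$ of logarithmic forms in this space. We claim that $\mathcal L\subset\mathcal H$.

Assume $v(h_1)=-s$. Then $h_1^{-1}\mathcal H\subset\mathcal L$, and $\dlog h_1$ is primitive in $\mathcal L$. By the theorem of elementary divisors, there are a basis $\eta_1=\dlog h_1,\eta_2,\dots,\eta_n$ of $\mathcal L$ and elements $a_1=h_1,a_2,\dots,a_n$ of $F$ such that the $a_i\eta_i$ form a basis of $\mathcal H$ and $v(a_1)\le\dots\le v(a_n)$. By \eqref{omega},
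\[
\omega=\sum_{i=1}^na_i\,\xi_i\wedge\eta_i
\]
for some logarithmic forms $\xi_i$.

Suppose that $v(a_n)>0$, and let $\omega'$ be the sum of the first $n-1$ terms. Then $v(\omega-\omega')>0$, so $\omega'$ is logarithmic. We have $\omega'^n=0$, and $\eta_1\wedge\omega'^{n-1}=0$ because $n\ge2$. Therefore
\[
v(\omega^n)>0\qquad\text{and}\qquad v(\dlog h_1\wedge\omega^{n-1})>0 .
\]
The first inequality is impossible if $v$ is logarithmic. The second is impossible if $v$ is symplectic, since the residue of $\dlog h_1\wedge\omega^{n-1}$ is then a non-zero multiple of the pull-back of $\omega^{n-1}|_E$. Thus $v(a_i)\le0$ for all $i$, which proves the claim.

Now $\dlog P\in\mathcal L\subset\mathcal H$, so $v(\partial P/\partial h_i)\ge v(P)$ for all $i$. Some iterated derivative of $P$ is a non-zero constant. Hence $v(P)\le0$.
\end{proof}

\begin{proposition}\label{infinity}
Let $f\in P_n^G$ be non-zero. Then $v(f)\le0$, and the inequality is strict unless $f\in\C[h_1,\dots,h_n]$.
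\end{proposition}

\begin{proof}
Let $f=\sum_{\chi\in\Lambda}f_\chi$ be the decomposition into $\T$-weights. By Lemma \ref{translation} we may assume that $f\ne f_0$. Choose $\chi$ with $f_\chi\ne0$ for which $R=\sum|\chi_i|$ is maximal. Put $\rho=-v(h_1\cdots h_n)$. Lemma \ref{translation} gives $\rho\ge s>0$. Since $(h_1\cdots h_n)^2\in K$, we also have $\rho\ge1/2$. Hence
\begin{equation}\label{three}
s+1\le3\rho .
\end{equation}

As $f$ is invariant, all the $f_{w\chi}$, $w\in W$, are non-zero. A polynomial of weight $\psi$ is the product of $\prod x_i^{\max(\psi_i,0)}y_i^{\max(-\psi_i,0)}$ and a polynomial in the $h_i$. The group $W$ is transitive on the coordinate lines and contains $-1$, so
\[
\prod_{w\in W}f_{w\chi}=(h_1\cdots h_n)^{|W|R/(2n)}\,P
\]
for some non-zero $P\in\C[h_1,\dots,h_n]$. We have $v(P)\le0$. After replacing $\chi$ by a suitable $w\chi$, we get
\begin{equation}\label{upper}
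v(f_\chi)\le-\frac{\rho R}{2n}.
\end{equation}

Let $\lambda_1,\dots,\lambda_n$ be vectors as in (A3), with coordinates bounded in absolute value by $\varepsilon<1/(12n^2)$. The derivation $\partial_j=\{\,\cdot\,,h_{\lambda_j}\}$ multiplies each non-zero $f_\psi$ by the integer $\langle\lambda_j,\psi\rangle$, which lies in $[-\varepsilon R,\varepsilon R]$. These $n$ integers determine $\psi$. So the operator
\[
\prod_{j=1}^n\ \prod_{\substack{c\in\Z,\ |c|\le\varepsilon R\\ c\ne\langle\lambda_j,\chi\rangle}}(\partial_j-c)
\]
sends $f$ to a non-zero constant multiple of $f_\chi$. It has at most $2n\varepsilon R$ factors. By \eqref{bracket}, each factor lowers $v$ by at most $s+1$. With \eqref{three} and \eqref{upper}, this gives
\[
v(f)\le v(f_\chi)+2n\varepsilon R(s+1)\le\rho R\Big(6n\varepsilon-\frac1{2n}\Big)<0.\qedhere
\]
\end{proof}

\section{Divisors at finite distance}

\subsection{Classification}
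Let $Z$ be a prime divisor of $\mathbb A^n=\Spec\C[h_1,\dots,h_n]$, with equation $g$ and local ring $\mathcal O_Z$. For $\nu\in\mathbb R^n$, define a valuation of $F$ by
\[
v_{Z,\nu}\Big(\sum a_\chi x^\chi\Big)=\min_\chi\big(\ord_Za_\chi+\langle\nu,\chi\rangle\big),\qquad a_\chi\in k.
\]
If $\nu\in\Lambda^\vee$, this is the divisor given by the special fibre of
\[
\mathcal Y_{Z,\nu}=\Spec\mathcal O_Z\big[g^{-\langle\nu,\chi\rangle}x^\chi:\chi\in\Lambda\big].
\]
By \eqref{omega}, the form $\omega^n$ generates the canonical sheaf of this regular scheme. The form $\omega$ is logarithmic along the special fibre, with residue $dh_\nu|_Z$. Thus, for $\nu\in\Lambda^\vee$,
\begin{equation}\label{criterion}
v_{Z,\nu}\text{ is symplectic}\iff h_\nu\text{ is constant on }Z .
\end{equation}

\begin{example}\label{onV}
Consider the prime divisors of $V=\Spec P_n$, restricted to $F$. Those which dominate $\mathbb A^n$ give the prime divisors of $\Spec k[\Lambda]$. If $Z$ is not a coordinate hyperplane, there is one divisor of $V$ over $Z$, and it gives $v_{Z,0}$. Over $Z=\{h_i=0\}$ there are the two divisors $\{y_i=0\}$ and $\{x_i=0\}$, which give $v_{Z,0}$ and $v_{Z,e_i}$.
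\end{example}

The element $-1\in W$ sends $x^\chi$ to a constant multiple of $h^\chi x^{-\chi}$. For a hyperplane $Z$ through the origin, it follows that
\begin{equation}\label{flip}
v_{Z,\nu}\circ(-1)=
\begin{cases}
v_{Z,e_i-\nu}&\text{if }Z=\{h_i=0\},\\
v_{Z,-\nu}&\text{if $Z$ is not a coordinate hyperplane.}
\end{cases}
\end{equation}

\begin{lemma}\label{finite}
Let $v$ be a divisor of $K$ at finite distance.
\begin{itemize}
\item If $v$ is logarithmic, then $v(f)\le0$ for every non-zero $f\in P_n^G$.
\item If $v$ is symplectic, then either $v$ comes from a prime divisor of $V$, or its extension to $F$ is $v_{Z,j\lambda}$, where $\lambda\in\Lambda^\vee$ is primitive, $j\in\Z$, and $Z=\{h_\lambda=c\}$ for some $c\in\C$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Z\subset\mathbb A^n$ be the centre of $v$, of codimension $d$. Choose $g_1,\dots,g_n$ in the local ring of $Z$ whose differentials form a basis, and such that $g_1,\dots,g_d$ generate the maximal ideal. Then $\omega=\sum\xi_i\wedge dg_i$ with logarithmic $\xi_i$, and $v(dg_i)>0$ for $i\le d$. Hence $v(\omega^{n-d+1})>0$. So $d=0$ if $v$ is logarithmic, and $d\le1$ if $v$ is symplectic.

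Let $v$ be logarithmic. By \eqref{bracket}, the derivations $\{\,\cdot\,,h_i\}$ do not lower $v$. Each weight component $f_\chi$ is obtained from $f$ by applying a polynomial in these derivations, so $v(f_\chi)\ge v(f)$. If $f_\chi\ne0$, then $f_\chi f_{-\chi}$ is a non-zero element of $k$, on which $v$ is trivial. Thus $2v(f)\le0$.

Let $v$ be symplectic. Its inertia group in $W$ fixes $Z$ pointwise, so it is trivial by (A1). Hence $v$ is a symplectic divisor of $F$. Define $\nu\in\Lambda^\vee$ by $v(x^\chi)=\langle\nu,\chi\rangle$. The residue of $\omega$ vanishes, so $h_\nu$ is constant on $Z$.

If $d=0$, this gives $\nu=0$, and $v$ has a centre on $\Spec k[\Lambda]$. If $d=1$, then $0<v(g_1)\le v(\omega^n)=1$, and $v$ has a centre on the special fibre of $\mathcal Y_{Z,\nu}$. In both cases $\omega^n$ is regular on a regular model, so it vanishes along every exceptional divisor over that model. Therefore the centre of $v$ is a divisor. We conclude by Example \ref{onV} if $\nu=0$, and by writing $\nu=j\lambda$ otherwise.
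\end{proof}

\subsection{Twists}
Let $\lambda\in\Lambda^\vee$ be primitive and let $c\in\C^*$. Define a $k$-automorphism $\tau_{\lambda,c}$ of $k[\Lambda]$ by
\[
\tau_{\lambda,c}(x^\chi)=b_\chi x^\chi,\qquad b_\chi=\prod_{\mu\in W\lambda/\pm1}\Big(\frac{h_\mu-c}{h_\mu+c}\Big)^{\langle\mu,\chi\rangle}.
\]
Each factor is unchanged when $\mu$ is replaced by $-\mu$. We have $w(b_\chi)=b_{w\chi}$, so $\tau_{\lambda,c}$ commutes with $W$. It changes $\omega$ by a sum of terms
\[
\dlog\frac{h_\mu-c}{h_\mu+c}\wedge dh_\mu=0 .
\]
It is therefore a Poisson automorphism of $F$ and of $K$.

\begin{definition}\label{twist}
A \emph{twist} is an element of the abelian group generated by the $\tau_{\lambda,c}$.
\end{definition}

The hyperplanes $\{h_\mu=c\}$, $\mu\in W\lambda$, are distinct, and
\begin{equation}\label{shift}
v_{Z,\nu}\circ\tau_{\lambda,c}=
\begin{cases}
v_{Z,\nu+\mu}&\text{if }Z=\{h_\mu=c\}\text{ with }\mu\in W\lambda,\\
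v_{Z,\nu}&\text{otherwise.}
\end{cases}
\end{equation}
Extend the total degree in $x,y$ to rational functions by $\deg(a/b)=\deg a-\deg b$. The degree of an element of $k[\Lambda]$ is the largest degree of its weight components, and $\deg b_\chi=0$. So twists preserve degrees.

Let $M\subset K$ be a non-zero finite-dimensional $\C$-subspace. There is $q\in K_n^*$, unique up to a scalar, such that
\[
M^\natural=qM
\]
is a space of polynomials without a common factor. The function $q$ is a semi-invariant of $G$. Hence $f^\ell\in P_n^G$ for every $f\in M^\natural$, where $\ell=|G|$. We write $v(M^\natural)$ for the least value of $v$ on $M^\natural$, and $\deg M^\natural$ for the largest degree of its elements. The results obtained so far combine as follows.

\begin{proposition}\label{untwist}
For every $M$ there is a twist $\tau$ such that $v((\tau M)^\natural)\le0$ for all symplectic and all logarithmic divisors $v$ of $K$.
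\end{proposition}

\begin{proof}
Replace $M$ by a twist of it for which $\deg M^\natural$ is minimal, and suppose that $b=v(M^\natural)>0$. Then $v$ does not come from a divisor of $V$. By Proposition \ref{infinity} and Lemma \ref{finite}, we have $v=v_{Z,j\lambda}$, with $\lambda$ primitive, $j\in\Z$ and $Z=\{h_\lambda=c\}$.

Assume that $c=0$. For a general $f\in M^\natural$, the function $u(t)=v_{Z,t\lambda}(f^\ell)$ is concave on $\mathbb R$, and $u(0)=0$ by Example \ref{onV}. If $Z$ is not a coordinate hyperplane, then $u$ is even by \eqref{flip}, so $u(j)\le0$. If $Z=\{h_i=0\}$, we may take $\lambda=e_i$ by (A2). Then $u(0)=u(1)=0$, and $u(j)\le0$ because $j$ is an integer. Both cases contradict $b>0$.

Assume that $c\ne0$, and put $\tau=\tau_{\lambda,c}^j$. For a prime divisor $\Delta$ of $V$, consider
\[
\min_{f\in M^\natural}\ord_\Delta\tau(f^\ell).
\]
By \eqref{shift} this equals $\ell b$ for $\Delta=\{h_\lambda=c\}$. By $G$-invariance the same holds for every $\Delta=\{h_\mu=c\}$ with $\mu\in W\lambda$. For any other $\Delta$, the valuation $\ord_\Delta\circ\tau$ again comes from a divisor of $V$, by Example \ref{onV} and \eqref{shift}, so the minimum is zero. Writing $(\tau M)^\natural=q'\tau(M)$, we get, up to a scalar,
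\[
q'^\ell=\tau(q^\ell)\prod_{\mu\in W\lambda}(h_\mu-c)^{-\ell b}.
\]
Hence $\deg(\tau M)^\natural=\deg M^\natural-2b\,|W\lambda|$, which contradicts minimality.
\end{proof}

\section{Poisson fields of invariants}\label{poisson}

\subsection{Fibrations}

\begin{definition}
A proper subfield $B\subset K$ containing $\C$ is a \emph{log fibration} if $K$ is the function field of a normal projective variety $Y$ over $B$ such that $H^0(Y,\mathcal O_Y)=B$ and every prime divisor of $Y$ is symplectic or logarithmic.
\end{definition}

Such a subfield is algebraically closed in $K$.

\begin{example}\label{standard}
The field $k^W$ is a log fibration. Indeed, compactify $\Spec k[\Lambda]$ to the projective toric variety over $k$ defined by a $W$-invariant polytope. The semilinear action of $W$ extends to it, and we let $Y$ be the descended variety over $k^W$. By \eqref{omega}, the divisors that meet the torus are symplectic and the others are logarithmic.
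\end{example}

\begin{proposition}\label{fibration}
If $B\subset K$ is a log fibration, then $B\subset k^W$ or $k^W\subset B$.
\end{proposition}

\begin{proof}
Choose a finite-dimensional subspace $M\subset B$ which contains $1$ and generates $B$. Twists are the identity on $k$, so we may assume that $M$ itself satisfies the conclusion of Proposition \ref{untwist}. Write $M^\natural=qM$.

Every prime divisor $v$ of $Y$ is trivial on $B$, so $v(q)=v(M^\natural)\le0$. Thus $q^{-\ell}$ is regular on $Y$, and lies in $B$. It follows that $v(f)=0$ for all such $v$ and all non-zero $f\in M^\natural$.

If some divisor of $Y$ is at infinity, Proposition \ref{infinity} applied to $f^\ell$ shows that $M^\natural\subset\C[h_1,\dots,h_n]$. Since $q\in M^\natural$, we get $M\subset k$, and $B\subset k^W$. Otherwise the elements of $\C[h_1,\dots,h_n]^W$ are regular on $Y$, and $k^W\subset B$.
\end{proof}

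\begin{corollary}\label{notruled}
There is no Poisson field $L$ with $K\cong\Frac(L\otimes K_1)$. In particular, $K\not\cong K_n$.
\end{corollary}

\begin{proof}
Suppose that $K=L(x,y)$, where $\{x,y\}=1$ and $x,y$ Poisson commute with $L$. Then $L$ is finitely generated, with a non-degenerate bracket. For $c\in\C$ we have
\[
\omega=\omega_L+\dlog(x+c)\wedge d\big((x+c)y\big).
\]
So $B_c=L((x+c)y)$ is a log fibration, with $Y$ the projective line with coordinate $x+c$. Its transcendence degree is $2n-1>n$. By Proposition \ref{fibration}, $k^W\subset B_0\cap B_1=L$. But then $k^W(x)$ is a Poisson commutative subfield of transcendence degree $n+1$. This is impossible, as $\omega$ is non-degenerate.
\end{proof}

\subsection{Isomorphisms}

\begin{theorem}\label{iso}
Let $G'$ be a second admissible group, and let $\varphi\colon K_n^G\to K_n^{G'}$ be a Poisson isomorphism. Then $\varphi=g\circ\tau$, where $\tau$ is a twist and $g\in N(\T)$ satisfies $gGg^{-1}=G'$.
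\end{theorem}

\begin{proof}
We mark the objects attached to $G'$ with a prime. By Example \ref{standard} and Proposition \ref{fibration}, one of the fields $k^W$ and $\varphi^{-1}(k^{W'})$ contains the other. Both have transcendence degree $n$ and are algebraically closed in $K$, so they are equal.

We first extend $\varphi$ to $F$. Extend $\varphi|_{k^W}$ to an automorphism of an algebraic closure $\bar k$ of $k$. By base change we obtain an isomorphism
\[
\varphi\colon\Frac\bar k[\Lambda]\to\Frac\bar k[\Lambda'].
\]
It is Poisson, because brackets extend uniquely to algebraic extensions. The non-zero elements $f$ with $\{f,\bar k\}\subset\bar kf$ are exactly the monomials $bx^\chi$, $b\in\bar k^*$: the condition says that all $x_i\partial_{x_i}f/f$ lie in $\bar k$, so that $f$ has no zero or pole on the torus. Hence $\varphi(x^\chi)=b_\chi x^{\alpha\chi}$ for an isomorphism $\alpha\colon\Lambda\to\Lambda'$.

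Let $\beta\colon\Lambda^\vee\to\Lambda'^\vee$ be the inverse transpose of $\alpha$. The relation $\{x^\chi,h_\lambda\}=\langle\lambda,\chi\rangle x^\chi$ shows that $\varphi(h_\lambda)$ has constant gradient $\beta\lambda$ with respect to $h_1,\dots,h_n$. So $\varphi(h_\lambda)-h_{\beta\lambda}\in\C$. Thus $\varphi(k)=k$ and $\varphi(F)=F'$. In particular $b_\chi\in k$, and $\varphi$ conjugates $W$ to $W'$. The origin is the only fixed point of these groups on $\mathbb A^n$. Therefore $\varphi(h_\lambda)=h_{\beta\lambda}$, and $\varphi$ conjugates $-1\in W$ to $-1\in W'$.

Next we recover the coordinate hyperplanes. Let $Z=\{h_\lambda=0\}$, with $\lambda\in\Lambda^\vee$ primitive. By \eqref{criterion}, the symplectic divisors among the $v_{Z,\nu}$, $\nu\in\Lambda^\vee$, are those with $\nu\in\Z\lambda$. By \eqref{flip} and (A2), the element $-1$ fixes none of them if and only if $Z$ is a coordinate hyperplane. This property is preserved by $\varphi$. So $\beta$ permutes the coordinate axes, and by (A2) it is a signed permutation. After composing $\varphi$ with an element of $N(\T)$, and conjugating $G'$ accordingly, we may assume that $\beta=1$.

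Now $F=F'$, the map $\varphi$ is the identity on $k$, and $\varphi(x^\chi)=b_\chi x^\chi$. Also $W=W'$ as groups of matrices. The two actions of an element $w\in W$ on $F$ differ by an element of $\T$, and $\varphi$ intertwines them. Hence $w(b_\chi)/b_{w\chi}\in\C^*$. For a prime divisor $Z\subset\mathbb A^n$, define $\nu(Z)\in\Lambda^\vee$ by $\ord_Zb_\chi=\langle\nu(Z),\chi\rangle$. Then $\nu(wZ)=w\nu(Z)$.

The divisor $v_{Z,0}\circ\varphi=v_{Z,\nu(Z)}$ is symplectic. So if $\nu(Z)\ne0$, then $Z=\{h_{\nu(Z)}=c\}$ by \eqref{criterion}. Here $c\neq0$, since otherwise $Z=-Z$ and $\nu(Z)=-\nu(Z)$. By \eqref{shift}, there is a twist $\tau$ with the same function $Z\mapsto\nu(Z)$. The coefficients of $\varphi\circ\tau^{-1}$ have no zero or pole on $\mathbb A^n$, so this map is induced by an element $g\in\T$. Finally, $g(K_n^G)=K_n^{G'}$ implies $gGg^{-1}=G'$ by Galois theory.
\end{proof}

\section{Weyl skew fields}

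We pass from skew fields to Poisson fields by reduction modulo $p$. Reductions of this kind appear in \cite{Pre,Tik}. The Poisson bracket on the centre and the return to characteristic zero are taken from \cite{Tsu,BKK}. What we need in addition is a bound on degrees that does not depend on $p$.

\begin{proposition}\label{quantum}
Let $G$ and $G'$ be any finite subgroups of $\Sp_{2n}(\C)$. If $D_n^G\cong D_n^{G'}$, then $K_n^G\cong K_n^{G'}$ as Poisson fields.
\end{proposition}

\begin{proof}
Let $\varphi\colon D_n^G\to D_n^{G'}$ be an isomorphism. Recall that $D_n^G=\Frac A_n^G$, and that $A_n^G$ is finitely generated \cite{Mon}. Choose a finitely generated subring $R\subset\C$, smooth over $\Z$, which contains $1/(2|G||G'|)$ and the entries of the matrices in $G$ and $G'$. Let $Q=\Frac R$. After enlarging $R$, the map $\varphi$ restricts to an isomorphism $D_n(Q)^G\to D_n(Q)^{G'}$. Throughout, $p$ is a sufficiently large prime.

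\smallskip
\emph{Step 1: reduction.} Localizing $R$ at a prime minimal over $p$ gives a discrete valuation ring with uniformizer $p$. Let $\kappa_p$ be its residue field. The least valuation of the coefficients defines a valuation $u_p$ on $A_n(Q)$, and hence on $D_n(Q)$, with residue skew field $D_n(\kappa_p)$. By averaging, the residue skew field of $D_n(Q)^G$ is $D_n(\kappa_p)^G$. Any given non-zero element has $u_p=0$ for all large $p$.

Write each member of a finite generating set of $A_n(R)^{G'}$ as $\varphi(b)\varphi(c)^{-1}$, with $b,c\in A_n(R)^G$. For large $p$, these $\varphi(c)$ have $u_p=0$, and the images of the generators of $A_n(R)^G$ have $u_p\ge0$. So $\varphi$ induces a homomorphism
\[
\varphi_p\colon A_n(\kappa_p)^G\to D_n(\kappa_p)^{G'}
\]
whose image generates the target as a skew field.

Put $\xi=(x_1^p,\dots,x_n^p,y_1^p,\dots,y_n^p)$. The source of $\varphi_p$ is a domain, finite over the central subring $S=\kappa_p[\xi]^G$. Hence $\varphi_p(S)$ is central in the target, and the target has finite dimension over $\Frac\varphi_p(S)$. This field therefore has transcendence degree $2n$ over $\kappa_p$, so $\varphi_p$ is injective on $S$. Every non-zero ideal of the source meets $S$ non-trivially, so $\varphi_p$ is injective. It follows that $u_p\circ\varphi=u_p$, and that $\varphi_p$ extends to an isomorphism $D_n(\kappa_p)^G\to D_n(\kappa_p)^{G'}$.

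\smallskip
\emph{Step 2: centres.} The centre of $D_n(\kappa_p)$ is $\kappa_p(\xi)$. Since $p$ is odd, $G$ acts linearly on $\xi$, through the $p$-th powers of its matrix entries, and this action is faithful. By Galois descent, $D_n(\kappa_p)^G$ has centre $\kappa_p(\xi)^G$, and becomes $D_n(\kappa_p)$ after extension of scalars to $\kappa_p(\xi)$.

The centre carries the Poisson bracket that sends two elements to the residue of $[a,b]/p$, where $a,b$ are lifts. On $\kappa_p(\xi)$ this is the standard bracket, up to sign \cite{BKK}. So $\varphi_p$ restricts to a Poisson isomorphism $\kappa_p(\xi)^G\to\kappa_p(\xi)^{G'}$. We extend its scalars to an algebraic closure $\bar\kappa_p$.

\smallskip
\emph{Step 3: degrees.} Let $\Nm\colon D_n(\kappa_p)\to\kappa_p(\xi)$ be the determinant of left multiplication. By Step 2, it restricts to the corresponding norm of $D_n(\kappa_p)^G$ over its centre. Hence it commutes with $\varphi_p$.

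Suppose that $a\in A_n(\kappa_p)$ has total degree $e$ and leading form $\sigma(a)$. Compute $\Nm(a)$ in the basis of monomials with exponents less than $p$. The top degree part of the determinant is the norm of $\sigma(a)$ in the purely inseparable extension $\kappa_p(x,y)/\kappa_p(\xi)$. So $\Nm(a)$ is a polynomial of degree $ep^{2n-1}$ in $\xi$, with leading form $\sigma(a)^{p^{2n}}$.

Choose $a_1,\dots,a_l\in A_n(R)^G$, of the same degree $e>0$, whose leading forms have no common zero except the origin. This remains true modulo large $p$. Put $a_0=1$, and write $\varphi(a_i)=c_ic_0^{-1}$ with $c_i\in A_n(R)$ of degree at most $e'$. Then
\[
\varphi_p(\Nm a_i)=\Nm(c_i)/\Nm(c_0).
\]
For any valuation $u$ of $\bar\kappa_p(\xi)$ that is trivial on $\bar\kappa_p$, the condition on leading forms gives
\[
\min_{0\le i\le l}u(\Nm a_i)=ep^{2n-1}\min\big(0,u(\xi_1),\dots,u(\xi_{2n})\big).
\]
If $f\in\bar\kappa_p[\xi]^G$ has degree $d$, it follows that
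\[
u(f)\ge\frac{d}{ep^{2n-1}}\min_iu(\Nm a_i).
\]
Apply this to extensions of the valuations $\ord_\Delta\circ\varphi_p$, where $\Delta$ runs over the prime divisors of the projective space with affine coordinates $\xi$. The least common multiple of the polar divisors of the functions $\Nm(c_i)/\Nm(c_0)$ has degree at most $e'p^{2n-1}$. So the polar divisor of $\varphi_p(f)$ has degree at most $de'/e$. This bound does not depend on $p$. A similar bound holds for $\varphi_p^{-1}$.

\smallskip
\emph{Step 4: characteristic zero.} Let $\kappa$ be a non-principal ultraproduct of the fields $\bar\kappa_p$. Inside the ultraproduct of the $\bar\kappa_p(\xi)$, the field $\kappa(\xi)$ consists of the classes of sequences whose numerators and denominators have bounded degree. An invariant rational function is a quotient of invariant polynomials. By Step 3, the $\varphi_p$ therefore induce a Poisson isomorphism $\kappa(\xi)^G\to\kappa(\xi)^{G'}$.

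Here the groups act through the embedding $R\to\kappa$ given by reduction followed by the Frobenius map. The field $\kappa$ is algebraically closed of characteristic zero and has the cardinality of the continuum. So this embedding extends to an isomorphism $\C\to\kappa$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
The first two items are Corollary \ref{notruled} and Theorem \ref{iso}. The third follows from them by Proposition \ref{quantum}, applied to the pairs $(G,\{1\})$ and $(G,G')$.
\end{proof}

\section{Metacyclic groups}

It remains to produce admissible groups with rational quotient. Let $n\ge2$, let $r\ge2$ be even, and put $m=r^n+1$ and $\zeta=\exp(2\pi\sqrt{-1}/m)$. Write $x_{n+i}=y_i$. Let $G_{n,r}$ be the group generated by
\begin{align*}
a&\colon x_j\mapsto\zeta^{r^{j-1}}x_j\qquad(1\le j\le2n),\\
\sigma&\colon x_1\mapsto x_2\mapsto\cdots\mapsto x_{2n}\mapsto-x_1 .
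\end{align*}
Since $r^n\equiv-1\pmod m$, we have $a\in\T$. Also $\sigma\in N(\T)$, $\sigma^{2n}=-\mathrm{id}$ and $\sigma^{-1}a\sigma=a^r$. As $m$ is odd, $G_{n,r}\cong\Z/m\rtimes\Z/4n$.

\begin{lemma}\label{exadm}
If $r\ge12n^2$, then $G_{n,r}$ is admissible.
\end{lemma}

\begin{proof}
The group $W$ is generated by $w\colon h_1\mapsto\cdots\mapsto h_n\mapsto-h_1$. It is transitive on the coordinate lines, and $w^n=-1$. If $n\nmid j$, then $w^j$ preserves no coordinate line. It could then be a reflection only for $n=2$, but in that case its eigenvalues are $\pm\sqrt{-1}$. This proves (A1).

The group $G_0$ is cyclic of order $2m$, generated by $-a$, and it acts faithfully on each line $\C x_i$. This gives (A2).

The vector $\lambda=(1,r,\dots,r^{n-1})/m$ lies in $\Lambda^\vee$, and its coordinates are positive and less than $1/r$. Up to their order, the vectors $\lambda,w\lambda,\dots,w^{n-1}\lambda$ are the rows of a strictly diagonally dominant matrix. So they are linearly independent, and (A3) holds.
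\end{proof}

\begin{lemma}\label{rational}
The field $K_n^{G_{n,r}}$ is purely transcendental over $\C$.
\end{lemma}

\begin{proof}
Identify the group of Laurent monomials in $x_1,\dots,x_{2n}$ with $\Z[t]/(t^{2n}-1)$, so that $x_j$ corresponds to $t^{j-1}$. Up to the sign of a monomial, $\sigma$ acts as multiplication by $t$. The $a$-invariant monomials form the ideal $I$ of those $P$ with $P(r)\equiv0\pmod m$. It has index $m$, and it contains
\[
\theta=1-\frac r2\,t^{-1}(1-t^n).
\]
The ideal generated by $\theta$ has index
\[
\prod_{z^{2n}=1}|\theta(z)|=\prod_{z^n=-1}|z-r|=m,
\]
so it equals $I$.

Let $u$ be the monomial corresponding to $\theta$. Then
\[
K_n^{\langle a\rangle}=\C(u,\sigma u,\dots,\sigma^{2n-1}u),
\]
and $\sigma$ acts linearly on these $2n$ generators. After diagonalizing this action, we see that the fixed field of $\sigma$ is generated by a basis of the lattice of invariant monomials in the eigenvectors.
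\end{proof}

\begin{proof}[Proof of the Main Theorem]
The first item is Lemma \ref{rational}. The other assertions follow from Lemma \ref{exadm} and Theorem \ref{rigid}, because for fixed $n$ the groups $G_{n,r}$ have pairwise different orders.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD1} J.~Alev, F.~Dumas, \emph{Invariants du corps de Weyl sous l'action de groupes finis}, Comm. Algebra \textbf{25} (1997), 1655--1672.

\bibitem{AD2} J.~Alev, F.~Dumas, \emph{Op\'erateurs diff\'erentiels invariants et probl\`eme de Noether}, in: Studies in Lie Theory, Birkh\"auser, Boston, 2006.

\bibitem{BKK} A.~Belov-Kanel, M.~Kontsevich, \emph{The Jacobian conjecture is stably equivalent to the Dixmier conjecture}, Mosc. Math. J. \textbf{7} (2007), 209--218.

\bibitem{Bl} J.~Blanc, \emph{Symplectic birational transformations of the plane}, Osaka J. Math. \textbf{50} (2013), 573--590.

\bibitem{CDK} I.~Cheltsov, A.~Dubouloz, T.~Kishimoto, \emph{Toric $G$-solid Fano threefolds}, Selecta Math. \textbf{29} (2023).

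\bibitem{CK} A.~Corti, A.-S.~Kaloghiros, \emph{The Sarkisov program for Mori fibred Calabi--Yau pairs}, Algebr. Geom. \textbf{3} (2016), 370--384.

\bibitem{FS} V.~Futorny, J.~Schwarz, \emph{Noncommutative Noether's problem vs classic Noether's problem}, Math. Z. \textbf{295} (2020), 1323--1335.

\bibitem{GZ} K.~Goodearl, J.~J.~Zhang, \emph{Poisson fields of two variables}, arXiv:2605.24835.

\bibitem{HTWZ} H.~Huang, X.~Tang, X.~Wang, J.~J.~Zhang, \emph{Poisson valuations}, preprint, 2023.

\bibitem{IM} V.~A.~Iskovskikh, Yu.~I.~Manin, \emph{Three-dimensional quartics and counterexamples to the L\"uroth problem}, Mat. Sb. \textbf{86} (1971), 140--166.

\bibitem{Mon} S.~Montgomery, \emph{Fixed rings of finite automorphism groups of associative rings}, Lecture Notes in Math. 818, Springer, 1980.

\bibitem{Pre} A.~Premet, \emph{Modular Lie algebras and the Gelfand--Kirillov conjecture}, Invent. Math. \textbf{181} (2010), 395--420.

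\bibitem{Sch} J.~Schwarz, \emph{A Poisson analogue of Noether's problem}, arXiv:2002.02382.

\bibitem{Tik} A.~Tikaradze, \emph{The noncommutative Noether's problem is almost equivalent to the classical Noether's problem}, arXiv:2104.08674.

\bibitem{Tsu} Y.~Tsuchimoto, \emph{Endomorphisms of Weyl algebra and $p$-curvatures}, Osaka J. Math. \textbf{42} (2005), 435--452.

\end{thebibliography}

\end{document}
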